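\documentclass[12pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Surfaces of general type below the line $K^2=6\chi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}
\subsection{Main result}
All varieties are defined over $\mathbb C$. Let $X$ be a smooth minimal projective surface of general type, and write $K=K_X$ and $\chi=\chi(\cO_X)$. The \textit{degree} of a curve $E\subset X$ is $KE$. A \textit{self-correspondence} of $X$ is an irreducible surface $\Sigma\subset X\times X$, other than the diagonal $\Delta$, which dominates both factors. Its \textit{degree} is the larger of the degrees of its two projections. It \textit{has a fixed curve} if $\Sigma\cap\Delta$ contains a curve.

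Ramified covers give the basic examples, since one can take a suitable component of the fiber square. For instance, let $X$ be the cyclic cover of degree $d\ge2$ of an Abelian surface, branched along a smooth member of $|dH|$ with $H$ very ample. Then
$$
K^2=d(d-1)^2H^2,\qquad \chi=\frac{d(d-1)(2d-1)}{12}H^2,
$$
so that
$$
K^2=\Big(6-\frac{6}{2d-1}\Big)\chi .
$$
These surfaces start on the Severi line $K^2=4\chi$ and approach the line $K^2=6\chi$, which is the line $c_1^2=c_2$.

Our main theorem is a converse to this example. It makes no assumption on the irregularity or on the fundamental group.

\begin{theorem}\label{main}
For every $0<\varepsilon<6$ there is an integer $N=O(\varepsilon^{-8})$ with the following property. If $X$ is a minimal surface of general type with
$$
K^2\le(6-\varepsilon)\chi,
$$
then at least one of the following holds:
\begin{itemize}
\item[(1)] $X$ has a self-correspondence of degree at most $N$ with a fixed curve;
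\item[(2)] $X$ carries a big effective divisor all of whose components have degree at most $N$.
\end{itemize}
\end{theorem}

The constant $6$ is optimal. For smooth surfaces of degree $d$ in $\mathbb P^3$, the ratio $K^2/\chi$ tends to $6$ from below, and every curve has degree at least $d-4$ in the above sense. By Lazarsfeld and Martin \cite{LM}, a very general such surface with $d\ge6$ has no self-correspondence of degree less than $d-2$. So the theorem fails for $\varepsilon=0$.

Case (2) cannot occur if $K$ is divisible by an integer larger than $N$. It can also be omitted when the Picard number is bounded.

\begin{coro}\label{picard}
A minimal surface of general type with $K^2\le(6-\varepsilon)\chi$ has a self-correspondence with a fixed curve whose degree is bounded in terms of $\varepsilon$ and the Picard number.
\end{coro}

Structure results for smaller values of $K^2/\chi$ have a long history. By Castelnuovo's inequality, the canonical map is not birational if $K^2<3p_g-7$, and the region $K^2<4\chi$ is the subject of several conjectures of Reid \cite{Re}. Pardini \cite{Pa} proved the Severi inequality $K^2\ge4\chi$ for surfaces of maximal Albanese dimension, and Barja \cite{Ba} and Zhang \cite{Zh} extended it to all dimensions. Reid also conjectured that $K^2\ge6\chi$ if the Albanese map is birational onto its image. Barja, Pardini and Stoppino \cite{BPS} obtained $K^2\ge5\chi$ in this case, and Du and Ling \cite{DL} have recently proved the conjecture in the sharp form $K^2\ge6\chi+2q-6$. These proofs use the divisors of small degree which the Albanese variety provides on \'etale covers. We know of no earlier statement like Theorem \ref{main} that reaches the line $K^2=6\chi$ for regular surfaces.

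Combining our method with Pardini's covering trick, we can replace the Albanese variety by any residually finite quotient of the fundamental group.

\begin{theorem}\label{group}
Let $X$ be a minimal surface of general type, and let $\rho:\pi_1(X)\to G$ be a homomorphism to a residually finite group. Suppose that there are only finitely many irreducible curves whose normalization has fundamental group with finite image in $G$, and that their sum is not big. If $K^2<6\chi$, then there are a smooth projective surface $S$, two distinct surjective morphisms $p,q:S\to X$ and a point $s\in S$ such that $p(s)=q(s)$ and $\rho\circ p_*=\rho\circ q_*$ on $\pi_1(S,s)$.
\end{theorem}

\begin{coro}\label{domain}
Suppose that a minimal surface of general type has a generically injective holomorphic map to a complex torus, or to the quotient of a bounded domain by a residually finite group acting freely and properly discontinuously. Then $K^2\ge6\chi$.
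\end{coro}

The case of a torus is due to Du and Ling. The other case includes Shimura varieties and moduli spaces of curves with level structure.

We do not know whether case (2) can always be omitted from Theorem \ref{main}, or whether the correspondence in case (1) can always be obtained from a rational map of bounded degree.

\subsection{Idea of the proof}
Let $J^m$ be the bundle of $m$-jets of $\omega_X^2$. The Euler characteristic $\chi(J^m\otimes\omega_X^4)$ is a polynomial in $m$ with leading term $(K^2-6\chi)m^4/12$. We show that it is non-negative when (1) and (2) fail for an integer $N$ depending only on $m$. For this we study the kernel $M$ and the cokernel $Q$ of the evaluation map $H^0(\omega_X^2)\otimes\cO_X\to J^m$.

First, we show that a very negative quotient of $M$ forces a self-correspondence of bounded degree (Proposition \ref{vanishing}). We find it in the base locus of a linear system on $X\times X$.

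This would finish the proof if $Q$ were zero. However, $Q$ lives on the curves of small degree, and there may be many of them. We deform these curves away in their formal neighborhood, which is possible because $X$ is minimal. In the limit, $Q$ is exchanged for a quotient of $M$ whose Euler characteristic is no larger (Proposition \ref{exchange}), and the two contributions cancel.

Some of the ingredients have precedents. Moriwaki \cite{Mo} derived slope inequalities from kernels of evaluation maps. Powers of the ideal of the diagonal are a standard tool for Gaussian maps \cite{BEL}, and Du and Ling also work on the blow-up of $X\times X$ along $\Delta$. The idea that the curves on a minimal resolution disappear under a general deformation comes from Laufer \cite{La} and from Bogomolov and de Oliveira \cite{BO}. We prove the formal version that we need.

\section{Preliminaries}
We write $\omega=\omega_X$ and $\Omega=\Omega^1_X$. Fix an integer $m\ge10$ and put
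$$
t=m+2,\qquad r=600m^4,\qquad \tau=3r,\qquad N=10\tau^2 .
$$
Note that $t(2t+1)\le3m^2$. We consider the following hypothesis.
\begin{itemize}
\item[(H)] There are only finitely many irreducible curves of degree at most $N$ on $X$, and their sum $Z$ is not big.
\end{itemize}
We allow $Z=0$.

\subsection{Curves of small degree}
\begin{lemma}\label{cover}
Let $\psi$ be a dominant rational map of degree $d$ from $X$ to a smooth surface. If $\psi$ is ramified along a curve which it does not contract, then $X$ has a self-correspondence of degree less than $d$ with a fixed curve.
\end{lemma}

\begin{proof}
At a general point of the curve, $\psi$ has the analytic form $(x,y)\mapsto(x,y^e)$ with $e\ge2$. Take the component of the closure of the fiber square which contains the branch $x'=x$, $y'=\exp(2\pi i/e)y$.
\end{proof}

\begin{lemma}\label{reduction}
If $X$ satisfies neither (1) nor (2) of Theorem \ref{main}, then (H) holds.
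\end{lemma}

\begin{proof}
Only the finiteness needs a proof. The canonical model has an ample canonical class, so the curves of degree at most $N$ lie in finitely many algebraic families. If there are infinitely many of them, then one of them, say $F$, moves. It is nef and not big, so $F^2=0$. The members of its family are therefore the fibers of a fibration $f:X\to B$ of genus $g\ge2$, with $2g-2\le N$. Let $A$ be sufficiently ample on $B$. Together with $f$, two general sections of $\omega\otimes f^*A$ define a map $X\dashrightarrow B\times\mathbb P^1$ of degree $2g-2$. It is ramified along a horizontal curve, so Lemma \ref{cover} gives (1).
\end{proof}

From here to the end of Section 4, we assume (H).

\begin{lemma}\label{alpha}
There is a nef class $\alpha\in N^1(X)_{\mathbb R}$ with $K\alpha>0$ which is orthogonal to all components of $Z$. For every nonzero effective divisor $E$ supported on $Z$, we have
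$$
\chi(\cO_E(E))<0,\qquad H^1(E,\omega^2|_E)=0 .
$$
\end{lemma}

\begin{proof}
The class of $Z$ lies on the boundary of the pseudo-effective cone. A supporting hyperplane gives a nef class $\alpha\ne0$ with $\alpha Z=0$. It is then orthogonal to each component of $Z$. By the Hodge index theorem, we have $K\alpha>0$ and $E^2\le0$, and $E^2<0$ if $KE=0$. Hence
$$
\chi(\cO_E(E))=\tfrac12(E^2-KE)<0 .
$$
Finally, $H^1(2K)=0$, and $H^2(2K-E)=H^0(E-K)^\vee=0$ because $(E-K)\alpha<0$. This gives the last assertion.
\end{proof}

Put $W=H^0(X,\omega^2)$.

\begin{lemma}\label{seshadri}
Let $x\in X\setminus Z$, and let $D_x$ be the exceptional curve of the blow-up of $x$. Then $K-sD_x$ is nef and big for $0\le s<\tau$. Moreover, $W$ generates the $m$-jets of $\omega^2$ at $x$, and any $r+1$ distinct points of $X\setminus Z$ impose independent conditions on $W$.
\end{lemma}

\begin{proof}
A member of $|5K|$ is big, so (H) gives $5K^2>N$, that is, $K^2>2\tau^2$. Suppose that an irreducible curve $E$ has multiplicity $\mu\ge1$ at $x$, and that $KE<\tau\mu$. Adjunction and the Hodge index theorem give
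$$
\mu(\mu-1)-2\le KE+E^2<\tau\mu+\frac{\mu^2}{2}.
$$
So $\mu\le2\tau+3$ and $KE\le N$. Then $E\subset Z$, contrary to $x\notin Z$. Hence $K-\tau D_x$ is nef. The first assertion follows since $K$ is nef and big.

In particular, $K-(m+2)D_x$ is nef and big. For distinct points $x_0,\dots,x_r$ outside $Z$, the same is true of $K-2\sum D_{x_i}$, which is the average of the classes $K-2(r+1)D_{x_i}$. The other assertions now follow from the Kawamata--Viehweg vanishing theorem.
\end{proof}

\subsection{Numerical facts on jets}
Let $I$ be the ideal sheaf of $\Delta$, and let
$$
J^k=\mathrm{pr}_{1*}(\mathrm{pr}_2^*\omega^2\otimes\cO_{X\times X}/I^{k+1})
$$
be the bundle of $k$-jets of $\omega^2$. It has a filtration with quotients $\Sym^j\Omega\otimes\omega^2$ for $0\le j\le k$. Define $M$ and $Q$ by the evaluation sequence
\begin{equation}\label{evaluation}
0\longrightarrow M\longrightarrow W\otimes\cO_X\longrightarrow J^m\longrightarrow Q\longrightarrow0 .
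\end{equation}
By Lemma \ref{seshadri}, $Q$ is supported on $Z$.

\begin{lemma}\label{rr}
We have
$$
\frac{12\,\chi(J^m\otimes\omega^4)}{(m+1)(m+2)}=(m^2+13m+90)K^2-6(m^2+3m-1)\chi .
$$
\end{lemma}

\begin{proof}
The Riemann--Roch formula gives
$$
\frac{\chi(\Sym^j\Omega\otimes\omega^6)}{j+1}=\chi+\frac{(j+10)(j+12)}{8}K^2+\frac{j(j+2)}{24}(K^2-4c_2).
$$
Since $c_2=12\chi-K^2$, the right side equals
$$
\frac{j(j+2)}{3}(K^2-6\chi)+\Big(\frac{5j}{2}+15\Big)K^2+\chi .
$$
Multiply by $j+1$ and sum over $0\le j\le m$.
\end{proof}

\begin{lemma}\label{embed}
There is an injection $\Omega\to(\omega^{11})^{\oplus2}$. It can be chosen to be an isomorphism at the generic point of any given irreducible curve $R\not\subset Z$.
\end{lemma}

\begin{proof}
By Bombieri's theorem \cite{Bo}, $|5K|$ defines a morphism which is an embedding outside the $(-2)$-curves, and these lie in $Z$. The bundle $\Omega^1(2)$ on a projective space is globally generated. So $\Omega\otimes\omega^{10}=T_X\otimes\omega^{11}$ is generated by global sections outside $Z$. Choose two general sections and dualize.
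\end{proof}

\section{Positivity of the kernel}
Let $Y$ be the blow-up of $X\times X$ along $\Delta$, with exceptional divisor $D$ and projections $p_1,p_2:Y\to X$. The morphism $p_1$ is smooth, and its fiber over $x$ is the blow-up of $X$ at $x$. Write
$$
K_i=p_i^*K,\qquad Z_1=p_1^*Z,\qquad L=K_1+K_2-tD .
$$
The relative canonical class of $p_1$ is $K_2+D$.

Let $\mathcal B\subset X\times X$ be the set of common zeros of
$$
H^0(Y,2L)=H^0(X\times X,I^{2t}\otimes(\omega^2\boxtimes\omega^2)).
$$
It is invariant under the exchange of the factors and under the diagonal action of the automorphisms of $X$.

\begin{lemma}\label{base}
For a general $x\in X$, there are at most $r$ points $y\notin Z$ with $(x,y)\in\mathcal B$. Consequently, a component of $\mathcal B$ which dominates the first factor and is not contained in $X\times Z$ is a surface, and a self-correspondence contained in $\mathcal B$ has degree at most $r$.
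\end{lemma}

\begin{proof}
Let $w=\dim W=K^2+\chi$. For $a\ge2$, we have $h^0(\omega^a)=\chi+\binom a2K^2\le a^2w/2$. The space $H^0(2L)$ is the kernel of
$$
W\otimes W=H^0(W\otimes\omega^2)\longrightarrow H^0(J^{2t-1}\otimes\omega^2).
$$
By Lemma \ref{embed}, its codimension is at most
$$
\sum_{j=0}^{2t-1}(j+1)h^0(\omega^{11j+4})\le\frac{121}{2}t^2(2t+1)^2w\le rw .
$$
Suppose that it generates a subsheaf of rank $k$ of $W\otimes\omega^2$. A projection to $k$ suitable coordinates is injective on this subsheaf, so $h^0(2L)\le kw$. Hence $k\ge w-r$. This means that for general $x$, the sections $\sigma(x,\cdot)$ with $\sigma\in H^0(2L)$ form a subspace of codimension at most $r$ in $W$. By Lemma \ref{seshadri}, this subspace has at most $r$ base points outside $Z$.
\end{proof}

The next lemma deals with the components of $\mathcal B$ whose second projection is a curve.

\begin{lemma}\label{degenerate}
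Let $R\not\subset Z$ be an irreducible curve. There are only finitely many irreducible curves $\Gamma\subset Y$ such that
$$
\Gamma\not\subset D,\qquad p_1(\Gamma)\not\subset Z,\qquad p_2(\Gamma)=R,\qquad L\Gamma<0 .
$$
\end{lemma}

\begin{proof}
Let $\nu:\widetilde R\to X$ be the normalization of $R$, and put $d=KR>0$. Let $\mathcal E$ be the kernel of $W\otimes\cO_{\widetilde R}\to\nu^*J^{2t-1}$. The target has rank $n=t(2t+1)$. By Lemma \ref{embed}, its subsheaves have slope at most $22td$. So $\deg\mathcal E\ge-22tnd$.

Let $\mathcal E^+$ be the term of the Harder--Narasimhan filtration of $\mathcal E$ formed by the slopes $\ge-2d$. As a subbundle of a trivial bundle, it has degree at most $0$. Therefore
$$
-22tnd\le\deg(\mathcal E/\mathcal E^+)\le-2d\,\mathrm{rank}(\mathcal E/\mathcal E^+).
$$
It follows that $\mathcal E^+$ has corank at most $n+11tn\le r$ in $W\otimes\cO_{\widetilde R}$.

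Let $\Gamma$ be as in the statement, and let $v:\widetilde\Gamma\to\widetilde R$ be the map of normalizations. Evaluating sections at the first coordinate gives a homomorphism
$$
v^*\mathcal E^+\longrightarrow\cO_Y(2K_1-2tD)|_{\widetilde\Gamma}.
$$
The target has degree $2L\Gamma-2K_2\Gamma<-2d\deg v$, and all slopes of the source are at least $-2d\deg v$. So this homomorphism is zero. Thus for general $y\in R$, the first coordinates of the points of $\Gamma$ over $y$ are base points of the fiber $\mathcal E^+_y\subset W$, and they lie outside $Z$. By Lemma \ref{seshadri}, there are at most $r$ such curves $\Gamma$.
\end{proof}

\begin{prop}\label{vanishing}
Suppose that no component of $\mathcal B$ is a self-correspondence with a fixed curve. Then for every divisor $Z'$ supported on $Z$,
$$
\Hom(M,\cO_X(Z'-3K))=0 .
$$
\end{prop}

\begin{proof}
Suppose that $\varphi:M\to\cO_X(Z'-3K)$ is nonzero. We will restrict it to a curve whose class is almost proportional to $\alpha$.

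\textbf{Step 1}. We choose a constant $c$ which controls the contribution of $Z$.

By Lemma \ref{seshadri}, both $L$ and $2L-(K_2+D)$ are nef and big on every fiber of $p_1$ over $X\setminus Z$. By the relative base point free theorem \cite[Theorem 3-1-1]{KMM}, some positive multiple $aL$ is $p_1$-generated over $X\setminus Z$. Let $\mathfrak a\subset\cO_Y$ be the relative base ideal of $aL$ over $X$. Then
\begin{equation}\label{ideal}
\cO_Y(-cZ_1)\subset\mathfrak a
\end{equation}
for all large $c$.

Let $\Sigma\ne\Delta$ be a component of $\mathcal B$ which dominates the first factor. By Lemma \ref{base}, it does not contain $\Delta$. There are two possibilities.

\emph{Type I.} The first projection of $\Sigma\cap\Delta$ is contained in the union of $Z$ and a finite set. By the Nullstellensatz, for large $c$ we have
\begin{equation}\label{nullst}
\mathrm{pr}_1^*\cO_X(-cZ)\cdot\cO_\Sigma\subset I\cdot\cO_\Sigma
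\end{equation}
over the complement of this finite set.

\emph{Type II.} The intersection $\Sigma\cap\Delta$ contains the diagonal of an irreducible curve $R\not\subset Z$. Then $\Sigma$ is a surface by Lemma \ref{base}. By our assumption it does not dominate the second factor, so $\Sigma\subset X\times R$.

Fix $c>0$ such that \eqref{ideal} holds, and \eqref{nullst} holds for all components of type I.

\textbf{Step 2}. We choose the curve.

By Lemma \ref{alpha}, there is an ample divisor $H$, with its ray close to that of $\alpha$, such that
\begin{equation}\label{close}
(K-(t+1)cZ)H>0,\qquad (K-Z')H>0 .
\end{equation}
Let $C$ be a general member of $|bH|$ with $b\gg0$. It is smooth, and $KC\ge t$. By Miyaoka's generic semipositivity theorem \cite{Mi}, $\Omega|_C$ is nef. We may assume that $C$ avoids any given finite set and differs from any given finite list of curves.

Put $Y_C=p_1^{-1}(C)$. We claim that
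\begin{equation}\label{horizontal}
L\Gamma\ge-tc\,Z_1\Gamma
\end{equation}
for every irreducible curve $\Gamma\subset Y_C$ which dominates $C$. Note that $Z_1\Gamma\ge0$.

If $\Gamma\subset D$, then $\cO_\Gamma(-D)$ is a quotient of the pull-back of $\Omega|_C$, so $L\Gamma\ge0$. Now let $\Gamma\not\subset D$. If its image in $X\times X$ is not contained in $\mathcal B$, then $L\Gamma\ge0$ again. Otherwise the image lies in a component $\Sigma\ne\Delta$ of $\mathcal B$, which dominates the first factor because $C$ is general.

If $\Sigma$ is of type I, then \eqref{nullst} gives $D\Gamma\le cZ_1\Gamma$, which implies \eqref{horizontal}. If $\Sigma$ is of type II and $p_2(\Gamma)=R$, then $L\Gamma\ge0$, because $C$ is not the projection of any of the finitely many curves in Lemma \ref{degenerate}. In the remaining case $p_2(\Gamma)$ is a point. Then $D\Gamma\le1$ since $C$ is smooth, and $L\Gamma\ge KC-t\ge0$. This proves the claim.

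\textbf{Step 3}. We apply a vanishing theorem on the threefold $Y_C$.

Let $\mu:Y'\to Y_C$ be a log resolution of $\mathfrak a\cdot\cO_{Y_C}$ which is an isomorphism over $C\setminus Z$, and let $\pi:Y'\to C$ be the projection. Write $\mathfrak a\cdot\cO_{Y'}=\cO_{Y'}(-aF)$. The $\mathbb Q$-divisor $F$ is vertical, and $0\le F\le c\mu^*Z_1$ by \eqref{ideal}. Consider
$$
P=\mu^*(L+K_1)-F .
$$
It is non-negative on vertical curves by the definition of $\mathfrak a$, and on horizontal curves by \eqref{close} and \eqref{horizontal}. So $P$ is nef. It is also big on the general fiber of $\pi$.

The divisor $A=(K-Z')|_C$ has positive degree by \eqref{close}. Hence $P+\pi^*A$ is nef and big, and the Kawamata--Viehweg vanishing theorem gives
$$
H^1(Y',K_{Y'}+\lceil P\rceil+\pi^*A)=0 .
$$
Put $\mathcal V=\pi_*\cO_{Y'}(K_{Y'/C}+\lceil P\rceil)$. By the Leray spectral sequence, we get $H^1(C,\mathcal V\otimes\omega_C(A))=0$. By Serre duality,
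\begin{equation}\label{nohom}
\Hom(\mathcal V,\cO_C(-A))=0 .
\end{equation}

On the other hand,
$$
K_{Y_C/C}+L+K_1=2K_1+2K_2-(m+1)D .
$$
The direct image of $\cO_{Y_C}(2K_2-(m+1)D)$ on $C$ is the kernel of $W\otimes\cO_C\to J^m|_C$. This kernel is $M|_C$, since $C$ contains no associated point of $Q$. As $F$ is effective and vertical, $\mathcal V$ is a subsheaf of full rank of $(M\otimes\omega^2)|_C$. Since $C$ is general, $\varphi$ induces a nonzero map
$$
\mathcal V\longrightarrow\cO_C(Z'-K)=\cO_C(-A),
$$
which contradicts \eqref{nohom}.
\end{proof}

\section{Deforming the curves of small degree}
This section is devoted to the following statement.

\begin{prop}\label{exchange}
There is a coherent subsheaf $M'\subset M$ such that $M/M'$ is supported on $Z$ and
$$
\chi((M/M')\otimes\omega^4)\le\chi(Q\otimes\omega^4).
$$
\end{prop}

We may assume that $Q\ne0$. We begin by constructing a deformation of the formal completion $\widehat X$ of $X$ along $Z$.

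Let $V_0\subset X$ be the subscheme defined by the zeroth Fitting ideal of $Q$. It is projective and supported on $Z$. Cover $Z$ by two affine open subsets $U_1$ and $U_2$, and put $U_{12}=U_1\cap U_2$. Choose vector fields $\theta_1,\dots,\theta_h$ on $\widehat X|_{U_{12}}$, with $h\ge1$, whose \v Cech classes span $H^1(V_0,T_X|_{V_0})$. Let $\Lambda=\mathbb C[[s_1,\dots,s_h]]$, with maximal ideal $\mathfrak m$. Glue the sheaves of rings $\cO_{\widehat X}[[s_1,\dots,s_h]]$ on $U_1$ and $U_2$ by the automorphism
$$
\exp(s_1\theta_1+\cdots+s_h\theta_h).
$$
We obtain a noetherian formal scheme $\mathfrak X$ over $\Lambda$ whose reduction modulo $\mathfrak m$ is $\widehat X$. Its completed local rings at closed points are isomorphic to $\Lambda[[x,y]]$. The sheaves $\omega$, $T_X$ and $J^m$ are natural under automorphisms. So they extend to locally free sheaves $\omega_\Lambda$, $T_\Lambda$ and $J_\Lambda$ on $\mathfrak X$, and sections of $\omega_\Lambda^2$ have jets in $J_\Lambda$.

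By Lemma \ref{alpha}, $H^1(nZ,\omega^2|_{nZ})=0$ for all $n$. The spaces $H^0(nZ,\omega^2|_{nZ})$ are finite dimensional, so they satisfy the Mittag-Leffler condition, and $H^1(\widehat X,\omega^2)=0$. Hence a basis of $W$ lifts, order by order, to sections of $\omega_\Lambda^2$. Taking their jets, we get an exact sequence
\begin{equation}\label{family}
W\otimes\cO_{\mathfrak X}\longrightarrow J_\Lambda\longrightarrow Q_\Lambda\longrightarrow0,
\end{equation}
which reduces modulo $\mathfrak m$ to the corresponding part of \eqref{evaluation} on $\widehat X$.

Let $V\subset\mathfrak X$ be defined by the zeroth Fitting ideal of $Q_\Lambda$. Its reduction modulo $\mathfrak m$ is $V_0$, so it is a proper $\mathfrak m$-adic formal scheme. Since $\dim V_0\le1$, an ample line bundle on $V_0$ lifts to $V$. By Grothendieck's existence and comparison theorems, we may regard $V$ as a projective $\Lambda$-scheme, and identify the formal and algebraic coherent sheaves on it and their cohomology. In particular, $Q_\Lambda$ is a coherent sheaf on this scheme.

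\begin{lemma}\label{nocurve}
The generic fiber of $V\to\Spec\Lambda$ is finite or empty.
\end{lemma}

\begin{proof}
The fibers have dimension at most one. Suppose that the generic fiber contains an integral curve $\mathcal C_\eta$, and let $\mathcal C\subset V$ be its closure, with the reduced structure. The local rings of $\mathcal C$ at closed points are excellent domains of dimension $h+1$. Their completions are thus reduced and equidimensional quotients of $\Lambda[[x,y]]$ of codimension one. So $\mathcal C$ is locally defined in $\mathfrak X$ by one equation. This equation is nonzero modulo $\mathfrak m$, because the special fiber $E$ of $\mathcal C$ is a subscheme of $V_0$. It follows that $\mathcal C$ is flat over $\Lambda$, and that $E$ is a nonzero effective divisor supported on $Z$.

Let $\mathcal N$ be the normal bundle of $\mathcal C$ in $\mathfrak X$, and consider the natural map
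$$
\beta:H^1(\mathcal C,T_\Lambda|_{\mathcal C})\longrightarrow H^1(\mathcal C,\mathcal N).
$$
On each of the two charts of $\mathfrak X$ there is a derivation $\partial/\partial s_i$. The difference of these two derivations is a section $\kappa_i$ of $T_\Lambda$ on $U_{12}$, and $\kappa_i\equiv\pm\theta_i$ modulo $\mathfrak m$. Since the fibers are curves, the reduction of the source of $\beta$ modulo $\mathfrak m$ is $H^1(E,T_X|_E)$, which is a quotient of $H^1(V_0,T_X|_{V_0})$. By Nakayama's lemma, the classes of the $\kappa_i$ generate the source of $\beta$.

Each of the two derivations $\partial/\partial s_i$, applied to the ideal of $\mathcal C$, defines a section of $\mathcal N$ on its chart. So the image of $\kappa_i$ in $\mathcal N$ is a coboundary. We conclude that $\beta=0$.

Now $\mathcal C_\eta$ is a reduced curve in characteristic zero, so it is generically smooth. Hence $T_\Lambda|_{\mathcal C_\eta}\to\mathcal N|_{\mathcal C_\eta}$ has a cokernel of finite length, and it is surjective on $H^1$. Since $\beta=0$, we get $H^1(\mathcal C_\eta,\mathcal N)=0$. But by flatness and Lemma \ref{alpha},
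$$
\chi(\mathcal C_\eta,\mathcal N)=\chi(\cO_E(E))<0,
$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exchange}]
By Lemma \ref{nocurve} and the semicontinuity of the fiber dimension, $V$ has finite fibers outside the zero locus of some nonzero $g\in\Lambda$. Choose a homomorphism $\Lambda\to\mathbb C[[u]]$ of the form $s_i\mapsto a_iu$ which does not kill $g$. We denote the base change by a subscript $u$. Then $Q_u$ is a coherent sheaf on the projective $\mathbb C[[u]]$-scheme $V_u$, whose generic fiber is finite, and $Q_u/uQ_u=Q$.

Let $Q'$ be the kernel of the multiplication by $u$ on $Q_u$. It is a coherent sheaf on $V_0$. The derived special fiber and the generic fiber of $R\Gamma(Q_u\otimes\omega_u^4)$ have the same Euler characteristic. So the difference
$$
\chi(Q\otimes\omega^4)-\chi(Q'\otimes\omega^4)
$$
is the Euler characteristic of a sheaf on a finite scheme, and is non-negative.

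Multiplication by $u$ is injective on $W\otimes\cO_{\mathfrak X_u}$ and on $J_u$, with cokernels $W\otimes\cO_{\widehat X}$ and $J^m|_{\widehat X}$. The snake lemma, applied to the base change of \eqref{family}, gives an exact sequence
$$
M|_{\widehat X}\longrightarrow Q_u\stackrel{u}{\longrightarrow}Q_u .
$$
Thus $M|_{\widehat X}$ surjects onto $Q'$. This surjection factors through $M|_{V_0}$, so it defines a surjection $M\to Q'$ on $X$. Its kernel is the required subsheaf $M'$.
\end{proof}

The inequality $\chi(\cO_E(E))<0$ fails for a $(-1)$-curve, which indeed survives in every deformation.

\section{Proof of Theorem \ref{main}}
Propositions \ref{vanishing} and \ref{exchange} give the following explicit inequality.

\begin{theorem}\label{explicit}
Suppose that (H) holds, and that no component of $\mathcal B$ is a self-correspondence with a fixed curve. Then
$$
K^2\ge\frac{6(m^2+3m-1)}{m^2+13m+90}\,\chi\ge\Big(6-\frac{60}{m}\Big)\chi .
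$$
\end{theorem}

\begin{proof}
Let $M'$ be as in Proposition \ref{exchange}. It contains $M(-Z')$ for some divisor $Z'$ supported on $Z$. By Serre duality and Proposition \ref{vanishing},
$$
H^2(M'\otimes\omega^4)^\vee=\Hom(M',\omega^{-3})\subset\Hom(M,\cO_X(Z'-3K))=0 .
$$
Since $\omega^4$ has no higher cohomology, we deduce that
$$
\chi(M'\otimes\omega^4)\le h^0(M'\otimes\omega^4)\le h^0(W\otimes\omega^4)=\chi(W\otimes\omega^4).
$$
By \eqref{evaluation} and Proposition \ref{exchange},
\begin{eqnarray*}
\chi(J^m\otimes\omega^4)&=&\chi(W\otimes\omega^4)-\chi(M\otimes\omega^4)+\chi(Q\otimes\omega^4)\\
&\ge&\chi(W\otimes\omega^4)-\chi(M'\otimes\omega^4)\ \ge\ 0 .
\end{eqnarray*}
Now Lemma \ref{rr} gives the first inequality. The second is elementary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $m=\lceil61/\varepsilon\rceil$, and let $N$ be as in Section 2. Suppose that (1) and (2) both fail. Then (H) holds by Lemma \ref{reduction}. By Lemma \ref{base}, a self-correspondence in $\mathcal B$ has degree at most $r\le N$, so it has no fixed curve. Theorem \ref{explicit} now gives $K^2>(6-\varepsilon)\chi$, a contradiction.
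\end{proof}

\begin{proof}[Proof of Corollary \ref{picard}]
We may assume that we are in case (2). By the Zariski decomposition, the components of the big divisor span a subspace of $N^1(X)_{\mathbb Q}$ which contains a class of positive square. Choose a basis $E_1,\dots,E_k$ of this subspace among the components. Adjunction and the Hodge index theorem give
$$
-N-2\le E_i^2\le N^2,\qquad (E_i+E_j)^2\le4N^2,
$$
and $E_iE_j\ge0$ for $i\ne j$. Since $k$ is at most the Picard number, there are finitely many possibilities for the intersection matrix. So there is an integral combination $E$ of the $E_i$, with bounded coefficients, such that $E^2>0$. Then $K^2\le(KE)^2$ is bounded.

Three general sections of $\omega^5$ define a morphism $X\to\mathbb P^2$ of degree $25K^2$. By the purity of the branch locus, its Stein factorization is ramified along a curve. We conclude by Lemma \ref{cover}.
\end{proof}

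\section{Proof of Theorem \ref{group}}
We may assume that $\rho$ is surjective. Choose a decreasing sequence of normal subgroups $G_i\subset G$ of finite index with trivial intersection, and let $X_i\to X$ be the corresponding \'etale covers. They are minimal and have the same ratio $K^2/\chi$ as $X$. Fix $m\ge10$ with $K^2<(6-60/m)\chi$.

\begin{lemma}\label{tower}
The surface $X_i$ satisfies (H) for all large $i$.
\end{lemma}

\begin{proof}
For an irreducible curve $E\subset X$, let $G_E\subset G$ be the image of the fundamental group of its normalization. The curves of degree at most $N$ form a bounded family. After a finite stratification of its base, their normalizations form topological fiber bundles. So their groups $G_E$ fall into finitely many conjugacy classes. For large $i$, each infinite one has more than $N$ elements modulo $G_i$.

Let $E'\subset X_i$ be an irreducible curve of degree at most $N$, with image $E$. Then $KE\le N$, and the degree of $E'$ is $KE$ times the order of the image of $G_E$ in $G/G_i$. If $G_E$ were infinite, then $E$ would not be a $(-2)$-curve, and this product would exceed $N$. So $G_E$ is finite. The lemma follows from the assumption of Theorem \ref{group}, because the pull-back of a divisor which is not big is not big.
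\end{proof}

\begin{proof}[Proof of Theorem \ref{group}]
Two distinct maps from a connected surface to $X_i$ which agree at a point remain distinct as maps to $X$. So we may replace $X$ by a cover, and assume that $X$ and all $X_i$ satisfy (H). Let $\mathcal B_i\subset X_i\times X_i$ be the base locus of Section 3. By Theorem \ref{explicit}, it contains a self-correspondence $\Sigma_i$ with a fixed curve.

Pulling back sections shows that $\mathcal B_i$ maps into $\mathcal B$. The image of $\Sigma_i$ is not $\Delta$. Indeed, the preimage of $\Delta$ is the disjoint union of the graphs of the deck transformations, while $\Sigma_i$ meets the diagonal of $X_i$ and differs from it. By Lemma \ref{base}, the image of $\Sigma_i$ is a component of $\mathcal B$. Passing to a subsequence, we may assume that it is the same self-correspondence $\Sigma$ for all $i$.

Let $S$ be a resolution of $\Sigma$, with projections $p,q:S\to X$. They are distinct and surjective. The surface $\Sigma_i$ is the image of a connected component $S_i$ of the \'etale cover $S\times_{X\times X}(X_i\times X_i)$ of $S$. Its fixed curve is dominated by a curve in $S_i$, which lies over one of the finitely many curves in $S$ along which $p=q$. Passing to a subsequence again, we find a point $s\in S$ with $p(s)=q(s)$ such that every $S_i$ has a point over $s$ which maps to the diagonal of $X_i$.

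Let $\Pi\subset G\times G$ be the image of $\pi_1(S,s)$ under $(\rho\circ p_*,\rho\circ q_*)$. Label the sheets of $X_i$ near $p(s)$ by $G/G_i$, so that the monodromy acts on the right, the deck group acts on the left, and the above point of $S_i$ has the label $(1,1)$. Then $S_i$ contains the sheet $(g,h)$ near $s$ for every $(g,h)\in\Pi$. Since $\mathcal B_i$ is invariant under the diagonal action of the deck group, the sheet $(1,g^{-1}h)$ also maps into $\mathcal B_i$.

Over a general point of $S$ near $s$, these sheets give points of $\mathcal B_i$ with the same first coordinate. By Lemma \ref{base}, the set
$$
\{g^{-1}h:(g,h)\in\Pi\}
$$
has at most $r$ elements modulo each $G_i$, and so it is finite. It is the orbit of $1$ under the right action $\gamma\cdot(g,h)=g^{-1}\gamma h$ of $\Pi$ on $G$. Therefore the stabilizer $\{(g,h)\in\Pi:g=h\}$ has finite index in $\Pi$. We finish by replacing $S$ with the corresponding finite \'etale cover.
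\end{proof}

\begin{proof}[Proof of Corollary \ref{domain}]
Write the map as $a:X\to\mathcal D/G$, where $\mathcal D$ is $\mathbb C^n$ or a bounded domain, and let $\rho=a_*$. If $G_E$ is finite, then a finite cover of the normalization of $E$ lifts to $\mathcal D$, so $a$ contracts $E$. The contracted curves are finite in number and have a negative definite intersection matrix. So if $K^2<6\chi$, Theorem \ref{group} provides $S$, $p$, $q$ and $s$.

Lift $a\circ p$ and $a\circ q$ to maps from the universal cover of $S$ to $\mathcal D$ which agree at a point over $s$. They are equivariant for the same homomorphism. We show that they coincide, as in the rigidity theorem of Borel and Narasimhan \cite{BN}. If $\mathcal D=\mathbb C^n$, their difference descends to a holomorphic map on $S$. If $\mathcal D$ is bounded, their Carath\'eodory distance descends to a continuous plurisubharmonic function on $S$. In both cases we get a constant, which vanishes at $s$. Hence $a\circ p=a\circ q$. Since $a$ is generically injective and $p$, $q$ are surjective, we get $p=q$, a contradiction.
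\end{proof}

\end{document}
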